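\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\full}{{\mathfrak W}}
\newcommand{\bded}{{\mathfrak{BA}}}
\newcommand{\sym}{\operatorname{\mathsf{Sym}}}
\newcommand{\alt}{\operatorname{\mathsf{Alt}}}
\def\pair<#1>{{\langle\!\langle}#1{\rangle\!\rangle}}

\begin{document}

\title{On non-amenability of automata groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bartholdi, Kaimanovich and Nekrashevych proved that bounded automata generate
amenable groups. We find the exact range of this theorem in Sidki's hierarchy:
over any alphabet with at least two letters, the group of automatic
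automorphisms of polynomial activity of degree $d$ is amenable if and only if
$d\le2$. We also construct non-amenable contracting self-similar groups. The
conformal dimension of their limit spaces can be arbitrarily close to $2$,
below which amenability is known.
\end{abstract}

\maketitle

\section*{Introduction}

Groups generated by finite automata supply many of the amenable groups whose
amenability has no elementary explanation. After Bartholdi and Vir\'ag
\cite{BV} had treated the Basilica group, Bartholdi, Kaimanovich and
Nekrashevych \cite{BKN} proved that every group generated by a \emph{bounded}
automaton is amenable. These groups belong to two larger classes, neither of
which contains a group with a non-abelian free subgroup \cite{Sidki04,Nek10}.
It was natural to hope that the theorem would extend to both.

The first class consists of the groups generated by automata of
\emph{polynomial activity} \cite{Sidki00}, the bounded automata being those of
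degree $0$. Sidki asked whether all these groups are amenable. Amir, Angel and
Vir\'ag proved this for degree $1$ in \cite{AAV1}, and for degree $2$ in
\cite{AAV2}, where they used the recurrence criterion of Juschenko,
Nekrashevych and de la Salle \cite{JNS}. Amir and Vir\'ag \cite{AV} showed that
transient Schreier graphs and non-trivial Poisson boundaries appear in degree
$3$. This rules out the known methods, but does not decide amenability.

The second class consists of the \emph{contracting self-similar groups}, whose
amenability is recorded as an open question in \cite{BKN}. Matte Bon,
Nekrashevych and Zheng \cite{MNZ} proved that a finitely generated contracting
group is amenable if its limit space has Ahlfors-regular conformal dimension
less than $2$. They also found a contracting group without the Liouville
property.

We answer both questions in the negative, and show that the two thresholds just
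mentioned are the true ones.

\medskip

\textbf{Main Result.} \emph{There is a non-amenable group generated by a finite
automaton of cubic activity on two letters. For every $\varepsilon>0$ there is
a finitely generated non-amenable contracting group whose limit space has
conformal dimension less than $2+\varepsilon$.}

\medskip

The proofs rest on two ideas. Suppose that a finite perfect group acts
diagonally on $N$ subtrees, and that each of them can be exchanged with a
subtree on which it acts trivially. Then almost invariance under the diagonal
action and the exchanges implies almost invariance under the direct product of
the $N$ copies, with a loss independent of $N$. A typical factor of the product
is then respected $N$ times better. In a self-similar group this improves an
almost invariant function without enlarging its support, which is eventually
absurd. The argument is a counterpart, for non-amenability, of the
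M\"unchhausen trick of \cite{BV,Kai}, and it settles the contracting case.

With polynomial activity there are too few copies on any one level. The second
idea is to accumulate the gain along a ray, on longer and longer stretches. We
can afford to descend $n$ levels if the generators of degree at most $1$ have
energy $n^{-5/4}$. During the descent, the generators of degrees $2$ and $3$
lower that energy to $O(n^{-3/2})$, which pays for a longer descent.

Several ingredients have precedents. Products of commuting subgroups acting on
disjoint subtrees were used to bound isoperimetric profiles in \cite{SZ,EZ}.
Spectral gaps of iterated wreath products were estimated recursively in
\cite{RSW}. The use of angles between fixed subspaces is familiar from
\cite{DJ}, and the commutator computation in Lemma~\ref{lem:finitary} is
standard for branch groups. The transience theorem of \cite{AV} suggested that
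degree $3$ should suffice, although we do not use it.

Section~\ref{sec:main} contains the precise statements and the contracting
examples. The inequality common to both proofs is obtained in
Section~\ref{sec:energy} and applied to contracting groups in
Section~\ref{sec:contr}. The cubic group is defined in Section~\ref{sec:cubic}
and shown to be non-amenable in Section~\ref{sec:descent}. An elementary fact
on representations of finite groups is left to the Appendix.

\section{Statement of the main results}\label{sec:main}

\subsection{Decomposition of tree automorphisms}

We follow the notation of \cite{BKN}. Let $X$ be a finite alphabet, and let
$\full$ be the automorphism group of the rooted tree $X^*$, regarded as a
discrete group. The \emph{decomposition} $g=\pair<g_x>_{x\in X}\sigma_g$
identifies $\full$ with $\full^X\rtimes\sym X$, where
\[
(gh)_x=g_xh_{\sigma_g(x)},\qquad \sigma_{gh}=\sigma_g\sigma_h .
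\]
Iterating it gives the \emph{states} $g_v$ for $v\in X^*$. An automorphism is
\emph{automatic} if it has finitely many states. A set $\Sigma\subset\full$ is
\emph{state-closed} if it contains all states of its elements. Thus any finite
set of automatic automorphisms lies in a finite state-closed set.

We identify $a\in\sym X$ with the automorphism $\pair<1,\dots,1>a$. We write
$\iota_v(g)$ for the automorphism which acts as $g$ on the subtree $vX^*$ and
trivially elsewhere. Then $a^{-1}\iota_x(g)a=\iota_{a(x)}(g)$ for $x\in X$. Left
multiplication by $a$ permutes the first-level states of an automorphism. Left
multiplication by $\iota_x(h)$ replaces $g_x$ by $hg_x$ and leaves the rest of
the decomposition unchanged. The derived subgroup of a group $H$ is denoted by
$H'$.

\subsection{Polynomial activity}

For $d\ge0$, let $\bded_d(X)$ be the group of automatic automorphisms $g$ such
that
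\[
|\{v\in X^n: g_v\ne1\}|=O(n^d).
\]
The theorem of \cite{BKN} says that $\bded_0(X)$ is amenable.

\begin{theorem}\label{thm:poly}
Let $|X|\ge2$. The group $\bded_d(X)$ is amenable if and only if $d\le2$.
\end{theorem}

The ``if'' part is the theorem of \cite{AAV2} that every automaton group of
degree at most $2$ is amenable. We prove the ``only if'' part.

\subsection{Contracting groups}

A state-closed group $G<\full$ is called \emph{self-similar}. It is
\emph{contracting} if there is a finite set which contains, for each $g\in G$,
all sufficiently deep states of $g$. For finitely generated $G$ with word length
$|\cdot|$, put
\[
\eta=\lim_{n\to\infty}\Bigl(\limsup_{|g|\to\infty}\max_{v\in X^n}
|g_v|/|g|\Bigr)^{1/n}.
\]
An estimate $|g_x|\le c|g|+c_1$ with $c<1$, valid for all $g\in G$ and $x\in X$,
implies that $G$ is contracting and that $\eta\le c$.

\begin{theorem}\label{thm:contr}
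For every $\varepsilon>0$ there are an alphabet $X$ and a finitely generated
non-amenable contracting group $G<\full$ with
$\log|X|/\log(1/\eta)<2+\varepsilon$.
\end{theorem}

The number $\log|X|/\log(1/\eta)$ is the infimum of the dimensions of the visual
metrics on the limit space, and it bounds the Ahlfors-regular conformal
dimension from above; see \cite{Nek26}. In view of \cite{MNZ}, the conformal
dimension in Theorem~\ref{thm:contr} therefore lies in $[2,2+\varepsilon)$. We
do not decide the case of dimension exactly $2$.

\subsection{Examples}

The first example resembles the groups of P.~M.~Neumann \cite{Neumann}, with
each entry of the recursion repeated many times. We have not optimized any
constants.

\begin{example}\label{ex:simple}
Let $X=I\sqcup J\sqcup\bar I\sqcup\{p,q\}$, where $|I|=|J|=|\bar I|=N$ is even,
and let $A=\alt X$. For $a\in A$ define $b(a)$ to act trivially on the first
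level, with states
\[
b(a)_x=b(a)\quad(x\in I),\qquad b(a)_x=a\quad(x\in J),\qquad
b(a)_x=1\quad\text{otherwise}.
\]
Then $B=b(A)$ is isomorphic to $A$, and $G=\langle A,B\rangle$ is self-similar.
An alternating word of length $n$ in $A$ and $B$ has at most $(n+1)/2$ letters
from $B$. Hence $|g_x|\le(|g|+1)/2$, and $G$ is contracting. We shall see that
$G$ is non-amenable if $N>14400$.
\end{example}

\begin{example}\label{ex:layers}
Let $X_0$ be the alphabet of Example~\ref{ex:simple}, let $L\ge5$ be odd, and
put $X=\{1,\dots,L\}\times X_0$. Call $X_i=\{i\}\times X_0$ the $i$th
\emph{layer}, and set
\[
A_1=\prod_{i=2,4,\dots,L-1}\alt(X_i\cup X_{i+1}),\qquad
A_2=\prod_{i=1,3,\dots,L-2}\alt(X_i\cup X_{i+1}).
\]
For $a\in A_1$, let $b_1(a)$ act trivially on the first level, with state
$b_1(a)$ on $\{1\}\times I$, state $a$ on $\{1\}\times J$, and trivial states
elsewhere. Define $b_2(a)$ for $a\in A_2$ in the same way in the layer $X_L$. Put
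$B_j=b_j(A_j)$ and $G=\langle A_1,A_2,B_1,B_2\rangle$. Since $A_1$ fixes $X_1$
and $A_2$ fixes $X_L$ pointwise, $A_j$ commutes with $B_j$.

The state of a word at $x\in X$ is the product of the states of its letters
along the trajectory of $x$. Non-trivial factors occur only in the first layer,
where they lie in the group $A_1B_1$, and in the last layer, where they lie in
$A_2B_2$. It takes at least $L-1$ letters to travel between these layers. Hence
$|g_x|\le2|g|/(L-1)+2$, so $G$ is contracting with $\eta\le2/(L-1)$. We shall
see that $G$ is non-amenable if $N=500000L$.
\end{example}

\section{Almost invariant vectors}\label{sec:energy}

\subsection{Energy}

Consider a unitary representation of $\full$. For a finite subgroup $H$, let
$P_H=|H|^{-1}\sum_{h\in H}h$ be the projection onto the $H$-invariant vectors.
The \emph{energy} of a vector $\psi$ with respect to $H$ is
\[
e_H(\psi)=\|\psi-P_H\psi\|^2 .
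\]
Its square root is a seminorm bounded by $\|\psi\|$, and
\begin{equation}\label{eq:disp}
\sqrt{e_H(\psi)}\le\max_{h\in H}\|h\psi-\psi\|\le2\sqrt{e_H(\psi)} .
\end{equation}
The displacement $\|g\psi-\psi\|$ is subadditive in $g$. If an orthogonal
projection $Q$ commutes with $P_H$, then
$e_H(\psi)=e_H(Q\psi)+e_H(\psi-Q\psi)$. Commuting orthogonal projections
$P_1,\dots,P_k$ satisfy
\begin{equation}\label{eq:union}
\|\psi-P_1\cdots P_k\psi\|^2\le\sum_i\|\psi-P_i\psi\|^2 .
\end{equation}

We let $\full$ act on $\ell^2(\full)$ by left translations. If $G<\full$ is
amenable, then by F\o lner's criterion there are finitely supported unit vectors
in $\ell^2(G)\subset\ell^2(\full)$ whose energies with respect to finitely many
given finite subgroups of $G$ are arbitrarily small. This is the only property
of amenability that we use.

\subsection{Separating diagonal copies}

\begin{defn}
Let $Z\subset X$, and let $z\mapsto\bar z$ be a bijection onto a set
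$\bar Z\subset X\setminus Z$. Let $H<\full$ be finite. A homomorphism
$\Delta:H\to\full$ \emph{copies $H$ to $Z$} if each $\Delta(h)$ acts trivially on
the first level and
\[
\Delta(h)_z=h,\qquad\Delta(h)_{\bar z}=1\qquad(z\in Z).
\]
Permutations $t_z\in\sym X$, $z\in Z$, are \emph{switches} for $\Delta$ if $t_z$
exchanges $z$ and $\bar z$, and every other letter $x$ moved by $t_z$ lies
outside $Z\cup\bar Z$ and satisfies $\Delta(h)_x=1$ for all $h\in H$.
\end{defn}

\begin{lem}\label{lem:sep}
Suppose that $\Delta$ copies $H$ to $Z$, and put
$\Pi=\prod_{z\in Z}P_{\iota_z(H')}P_{\iota_{\bar z}(H')}$. If a vector $\xi$ is
fixed by a family of switches for $\Delta$, then
\[
e_{\Delta(H)}(\xi)\ge e_{\Delta(H)}(\Pi\xi)+\tfrac14\|\xi-\Pi\xi\|^2 .
\]
\end{lem}

\begin{proof}
The projections $\Pi_z=P_{\iota_z(H')}P_{\iota_{\bar z}(H')}$ commute with one
another, with $\Delta(H)$ and with all the switches. Order $Z$ and put
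$\zeta_z=(1-\Pi_z)\prod_{y<z}\Pi_y\,\xi$. Then $\xi=\Pi\xi+\sum_z\zeta_z$ is an
orthogonal decomposition over which $e_{\Delta(H)}$ is additive. It remains to
show that $e_{\Delta(H)}(\zeta_z)\ge\frac14\|\zeta_z\|^2$.

Apply Lemma~\ref{lem:angle} to the three commuting representations
\[
\rho_0(h)=\Delta(h)\iota_z(h)^{-1},\qquad\rho_1(h)=\iota_z(h),\qquad
\rho_2(h)=\iota_{\bar z}(h).
\]
In its notation, $P_1=P_{\Delta(H)}$ and $P_2=t_z^{-1}P_1t_z$. Since $t_z$ fixes
$\zeta_z$, we have $\|P_1\zeta_z\|=\|P_2\zeta_z\|$. Since $\Pi_z\zeta_z=0$, the
lemma gives $\|P_1\zeta_z\|^2\le\frac34\|\zeta_z\|^2$.
\end{proof}

\section{Non-amenable contracting groups}\label{sec:contr}

\subsection{A criterion}

\begin{proposition}\label{pr:crit}
Let $G$ be generated by finite perfect groups $H_1,\dots,H_s$ of automatic
automorphisms, and measure length with respect to their union. Suppose that
homomorphisms $\Delta_j:H_j\to G$ copy the $H_j$ to one set $Z$, and have a
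common family of switches, generating a group $\Theta<G$. Suppose that all
elements of $\Theta$ and of the $\Delta_j(H_j)$ have length at most $\lambda$,
where $\lambda\ge1$. If $|Z|>100s^4\lambda^2$, then $G$ is non-amenable.
\end{proposition}

\begin{proof}
The stabilizer of a letter $z\in Z$ is a proper subgroup of $G$, and
$g\mapsto g_z$ maps it onto a group containing $G$. Hence $G$ is infinite.

Let $\Sigma$ be a non-empty finite state-closed set, and let $\theta$ be the norm
of $R=P_{H_s}\cdots P_{H_1}$ as an operator from $\ell^2(\Sigma)$ to
$\ell^2(\full)$. Choose a unit vector $\psi\in\ell^2(\Sigma)$ with
$\|R\psi\|=\theta$, and put $\psi_j=P_{H_j}\cdots P_{H_1}\psi$ and $\psi_0=\psi$.
Then $\sum_j\|\psi_{j-1}-\psi_j\|^2=1-\theta^2$, so that
\[
e_{H_j}(\psi)\le\|\psi-\psi_j\|^2\le\delta^2,\qquad\text{where }
\delta^2=s(1-\theta^2).
\]
In particular $\theta<1$, because an infinite group fixes no finitely supported
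unit vector.

Put $\xi=P_\Theta\psi$ and $\Pi_j=\prod_{z\in Z}P_{\iota_z(H_j)}$. By
\eqref{eq:disp}, $\|\psi-\xi\|\le2\lambda\delta$ and
$e_{\Delta_j(H_j)}(\xi)\le(4\lambda\delta)^2$. As $H_j$ is perfect,
Lemma~\ref{lem:sep} gives $\|\xi-\Pi_j\xi\|\le8\lambda\delta$. Therefore
$\|\psi-\Pi_j\psi\|\le10\lambda\delta$.

Let $\phi_j=\Pi_j\cdots\Pi_1\psi$ and $\phi_0=\psi$. By induction,
$\|\psi-\phi_j\|\le10j\lambda\delta$, and so
\[
\|\phi_{j-1}-\phi_j\|=\|(1-\Pi_j)\phi_{j-1}\|
\le\|(1-\Pi_j)\psi\|+\|\psi-\phi_{j-1}\|\le10s\lambda\delta .
\]
Summing the squares, we obtain
\begin{equation}\label{eq:upper}
1-\|\phi_s\|^2\le100s^4\lambda^2(1-\theta^2).
\end{equation}

On the other hand, the decomposition identifies $\ell^2(\full)$ with
$\ell^2(\full)^{\otimes X}\otimes\ell^2(\sym X)$. Since $\Sigma$ is state-closed,
$\psi$ lies in $\ell^2(\Sigma)^{\otimes X}\otimes\ell^2(\sym X)$. The operator
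$\Pi_s\cdots\Pi_1$ acts as $R$ in the factors indexed by $Z$ and as the identity
in the others. Hence $\|\phi_s\|\le\theta^{|Z|}$. Dividing \eqref{eq:upper} by
$1-\theta^2$ gives
\[
1+\theta^2+\dots+\theta^{2(|Z|-1)}\le100s^4\lambda^2<|Z| .
\]
Thus $\theta\le\theta_0$ for some $\theta_0<1$ independent of $\Sigma$. Every
finite subset of $G$ lies in some $\Sigma$, so $R$ has norm at most $\theta_0$ on
$\ell^2(G)$, and $G$ is non-amenable.
\end{proof}

\subsection{Proof of Theorem \ref{thm:contr}}

Consider first Example~\ref{ex:simple}. Take $Z=I$, $\bar Z=\bar I$ and
$t_z=(z\,\bar z)(p\,q)$. The inclusion of $B$ copies $B$ to $Z$. If $\tau\in A$ is
an involution exchanging $I$ with $J$ and fixing the other letters, then
$a\mapsto\tau b(a)\tau$ copies $A$ to $Z$. Proposition~\ref{pr:crit} applies with
$s=2$ and $\lambda=3$ as soon as $N>14400$.

In Example~\ref{ex:layers}, take $Z=\{1,\dots,L\}\times I$. Use the preceding
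switches within each layer, and let $\tau$ act as before in all layers at once.
Both $\Theta$ and $\tau$ lie in $\prod_i\alt X_i\subset A_1A_2$.

Let $\alpha_j\in A_j$ exchange the two layers in each factor of $A_j$, preserving
the second coordinate. These exchanges are even because $|X_0|$ is even. The
product $c=\alpha_1\alpha_2$ has order $L$ and permutes the layers cyclically.
For $b\in B_j$, the element
\[
\Delta(b)=(bc)^L=\prod_{k=0}^{L-1}c^kbc^{-k}
\]
consists of one copy of $b$ in each layer. Hence $\Delta$ copies $B_j$ to $Z$,
and $a\mapsto\tau\Delta(b_j(a))\tau$ copies $A_j$ to $Z$. We may take $s=4$ and
$\lambda=4L\ge3L+4$. For $N=500000L$ we have
$|Z|=LN>409600L^2=100s^4\lambda^2$, so $G$ is non-amenable. Finally,
\[
\frac{\log|X|}{\log(1/\eta)}\le\frac{\log(L(3N+2))}{\log((L-1)/2)}
\longrightarrow2\qquad(L\to\infty).\qed
\]

\section{A group of cubic activity}\label{sec:cubic}

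\subsection{The generators}

From now on $X=\{0,1\}^{53}$ and $m=2^{48}$. The letter $C$ denotes absolute
constants, which may depend on this alphabet and may change from line to line.

Let $R_0<\sym X$ be the automorphism group of the binary tree of depth $53$,
acting on its leaves, and put $R_{j+1}=R_j'$. Let $Y_j\subset X$ consist of the
binary words beginning with $j$ zeros. For $j\le4$, the group $R_j$ preserves
$Y_j$ and acts on it as the full automorphism group of a binary tree. This
follows by induction, because the derived subgroup of such a full group preserves
the two halves and contains all pairs $(g,g^{-1})$. Note that $|Y_5|=m$ and
$|Y_3|=4m$.

Put $A=R_4$ and $o=0^{53}\in Y_5$. Choose five disjoint pairs $y_i,\bar y_i$,
$0\le i\le4$, in $Y_4\setminus Y_5$, the two members of each pair differing only
in the last digit. The following properties hold.
\begin{itemize}
\item The group $A$ is transitive on $Y_4$, and some $\tau\in A$ exchanges $o$
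and $y_0$.
\item The stabilizer of the set $Y_5$ in $A$ is transitive on $Y_5$.
\item Some $t_i\in A$ acts on $Y_4$ as the transposition $(y_i\,\bar y_i)$.
\end{itemize}

Define injective homomorphisms $D_i:\full\to\full$ by the recursion
\[
D_i(g)=\iota_o(D_i(g))\,\iota_{y_i}(g).
\]
Thus $D_i(g)$ acts as $g$ below each vertex $o^ky_i$, $k\ge0$. The map $D_i$ sends
$\sym X$ into $\bded_0(X)$, and $\bded_d(X)$ into $\bded_{d+1}(X)$. It copies any
finite group to $\{y_i\}$, with switch $t_i$.

\begin{defn}
Put $K_1=D_0(R_0)$ and $K_2=D_0D_0(R_0)$. For $i=1,2$, define finite groups
\[
U_i=K_i'',\qquad V_i=D_i(K_i'),\qquad W_i=D_{i+2}D_i(K_i).
\]
The \emph{cubic group} $\mathfrak C$ is generated by $A$ and these six groups.
\end{defn}

The groups $U_i$, $V_i$ and $W_i$ have activity of degree at most $1$, $2$ and $3$
respectively, so $\mathfrak C<\bded_3(X)$. We write
\[
f_1=e_{U_1}+e_{U_2},\qquad f_2=e_{V_1}+e_{V_2},\qquad f_3=e_{W_1}+e_{W_2}.
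\]

\subsection{Reduction to the cubic group}

In Section~\ref{sec:descent} we shall prove

\begin{theorem}\label{thm:cubic}
The group $\mathfrak C$ is non-amenable.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
All states of elements of $\mathfrak C$ act on the first level by permutations
from $R_0$. Hence $\mathfrak C$ acts faithfully on the binary tree. A state at
binary level $53n+j$, where $0\le j<53$, is determined by a state at level $n$ of
$X^*$ and a binary word of length $j$, and it is trivial if the former state is.
So $\mathfrak C$ embeds in $\bded_3(\{0,1\})$.

For any alphabet containing $\{0,1\}$, let an automorphism of the binary tree act
on the longest binary prefix of a word and leave the remainder unchanged. This
embedding preserves both automaticity and activity. Thus, for every alphabet with
at least two letters and every $d\ge3$, the group $\bded_d$ contains
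$\mathfrak C$ and is non-amenable.
\end{proof}

The states of the generators of $\mathfrak C$ on the binary tree form a finite
automaton of cubic activity. It generates a group containing $\mathfrak C$, which
gives the first assertion of the Main Result.

\subsection{Large finite subgroups}

For $\ell\ge1$, define finite groups
\[
E_\ell=\langle\iota_v(R_3):v\in Y_3^k,\ 0\le k<\ell\rangle,\qquad
F_\ell=\langle\iota_v(A):v\in Y_4^k,\ 0\le k<\ell\rangle .
\]
Then $A=F_1\le F_\ell\le F_{\ell+1}$ and $F_\ell\le E_\ell'$. Moreover,
$\iota_z(F_\ell)\le F_{\ell+1}$ for $z\in Y_5$.

\begin{lem}\label{lem:finitary}
Every vector $\psi$ satisfies $e_{D_0(E_\ell)}(\psi)\le C(36m)^\ell f_1(\psi)$.
\end{lem}

\begin{proof}
Measure length with respect to $S=R_2\cup D_0(R_2)$, and note that
$D_0(S)=U_1\cup U_2$. For $s\in S$, put $\hat s=s$ if $s\in D_0(R_2)$, and
$\hat s=\tau^{-1}D_0(s)\tau$ otherwise. Then $\hat s$ is the product of
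$\iota_o(s)$ and an automorphism supported below $y_0$. The element
$t_0^{-1}\hat st_0$ has the same form with $\bar y_0$ in place of $y_0$. Both have
length at most $3$, since $\tau,t_0\in R_2$.

Iterating the substitution $s\mapsto\hat s$ gives an element of length at most
$3^k$ which is the product of $\iota_{o^k}(s)$ and an automorphism supported below
the vertices $o^jy_0$, $j<k$. The second substitution gives a similar element with
the vertices $o^j\bar y_0$. The commutator of two such elements, one of each kind,
formed from $s_1,s_2\in R_2$, is $\iota_{o^k}([s_1,s_2])$. Hence all elements of
$\iota_{o^k}(R_3)$ have length at most $C3^k$.

For $v\in Y_3^k$, the group $\iota_v(R_3)$ is conjugate to $\iota_{o^k}(R_3)$ by a
product of $k$ elements, one from each $\iota_{o^j}(R_3)$ with $j<k$. Its elements
therefore also have length at most $C3^k$. Applying $D_0$ and \eqref{eq:disp}, we
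obtain
\[
e_{D_0\iota_v(R_3)}(\psi)\le C9^kf_1(\psi).
\]
Let $M_k$ be the direct product of the $(4m)^k$ groups $\iota_v(R_3)$,
$v\in Y_3^k$. By \eqref{eq:union},
$e_{D_0(M_k)}(\psi)\le C(36m)^kf_1(\psi)$. Since $M_j$ normalizes $M_k$ for $j<k$,
we have $E_\ell=M_{\ell-1}\cdots M_0$. So each element of $D_0(E_\ell)$ displaces
$\psi$ by at most $C\sum_{k<\ell}(36m)^{k/2}\sqrt{f_1(\psi)}$, and
\eqref{eq:disp} completes the proof.
\end{proof}

\section{Non-amenability of the cubic group}\label{sec:descent}

Fix a finite state-closed set $\Sigma\subset\full$. No constant below depends on
it. Call a vector \emph{admissible} if it is a finitely supported function of norm
at most $1$ on $\full\times\Omega$, for some set $\Omega$, with support in
$\Sigma\times\Omega$. The group $\full$ acts by left translations on the first
coordinate.

An orbit of a finite subgroup $H$ has $|H|$ points, and it meets the support of an
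admissible vector $\psi$ in at most $|\Sigma|$ points. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:support}
e_H(\psi)\ge\bigl(1-|\Sigma|/|H|\bigr)\|\psi\|^2 .
\end{equation}
Assuming that $\mathfrak C$ is amenable, we shall construct admissible vectors
violating this inequality.

\subsection{Descending one level}

Fix $\ell\ge1$ and consider five finite groups $H_0,\dots,H_4$:
\[
\begin{array}{c|ccccc}
i&0&1&2&3&4\\\hline
H_i&E_\ell&K_1'&K_2'&D_1(K_1)&D_2(K_2)\\
D_i(H_i)&D_0(E_\ell)&V_1&V_2&W_1&W_2\\
H_i'&E_\ell'&U_1&U_2&V_1&V_2
\end{array}
\]

\begin{lem}\label{lem:step}
Let $\psi$ be admissible, and put $\epsilon=e_A(\psi)$. There are an admissible
vector $\psi^+$ and numbers $\kappa_0,\dots,\kappa_4\ge0$ such that
\begin{enumerate}
\item[(a)] $\|\psi\|^2-\|\psi^+\|^2\le
\epsilon+m\kappa_0+\kappa_1+\kappa_2+\kappa_3+\kappa_4$;
\item[(b)] $e_{D_i(H_i)}(\psi^+)+\frac14\kappa_i\le
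\bigl(\sqrt{e_{D_i(H_i)}(\psi)}+\sqrt\epsilon\,\bigr)^2$ for $0\le i\le4$;
\item[(c)] $e_{H_i'}(\psi^+)\le\kappa_i$ for $0\le i\le4$;
\item[(d)] $e_{F_j}(\psi^+)\le m^{-1}e_{F_{j+1}}(\psi)$ for $1\le j\le\ell$;
\item[(e)] $e_{F_j}(\psi^+)\le8\bigl(e_{D_0(E_j)}(\psi)+\epsilon\bigr)$ for
$j\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\xi=P_A\psi$, and define
\[
\Pi_i=P_{\iota_{y_i}(H_i')}P_{\iota_{\bar y_i}(H_i')},\qquad
\kappa_i=\|\xi-\Pi_i\xi\|^2,\qquad
Q=\prod_{i=0}^4\Pi_i\prod_{z\in Y_5\setminus\{o\}}P_{\iota_z(F_\ell)} .
\]
The factors of $Q$ act below distinct letters, so they commute. For a
one-dimensional character $\alpha$ of a finite group $H$, let $P_{H,\alpha}$ be the
projection onto the vectors on which $H$ acts by $\alpha$. These projections are
mutually orthogonal, and their sum is $P_{H'}$. For each tuple
$\chi=(\chi_0,\dots,\chi_4)$ of one-dimensional characters of $H_0,\dots,H_4$, put
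\[
Q_\chi=Q\prod_{i=0}^4P_{\iota_{y_i}(H_i),\chi_i}.
\]
The $Q_\chi$ are mutually orthogonal projections with sum $Q$, and they commute
with $\iota_o(\full)$.

We now make the state at $o$ the new first coordinate, and move all other data into
the second:
\[
\psi^+\bigl(g_o,\ ((g_x)_{x\ne o},\sigma_g,\omega,\chi)\bigr)
=|(Q_\chi\xi)(g,\omega)| .
\]
The action of $h$ on the new first coordinate corresponds to the action of
$\iota_o(h)$ on $g$. The vector $\xi$ is supported in $A\Sigma\times\Omega$, and
the first-level states of elements of $A\Sigma$ lie in $\Sigma$. The translations
which make up $Q_\chi$ do not change $g_o$. Hence $\psi^+$ is admissible, and
$\|\psi^+\|=\|Q\xi\|$.

If a finite group multiplies a function by a character, it fixes the absolute
value of that function. Also, taking absolute values does not increase distances.
Therefore, for any finite $H<\full$ and any one-dimensional characters
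$\alpha_\chi$ of $H$,
\begin{equation}\label{eq:abs}
e_H(\psi^+)\le\sum_\chi\|(1-P_{\iota_o(H),\alpha_\chi})Q_\chi\xi\|^2 .
\end{equation}
Trivial characters give, in particular,
\begin{equation}\label{eq:plain}
e_H(\psi^+)\le e_{\iota_o(H)}(Q\xi)\le e_{\iota_o(H)}(\xi).
\end{equation}
Since $\xi$ is $A$-invariant, the energy $e_{\iota_y(H)}(\xi)$ is the same for all
$y\in Y_4$.

(a) We have $\|\psi\|^2-\|\xi\|^2=\epsilon$. For $z\in Y_5$, the inclusion
$F_\ell\le H_0'$ gives
$e_{\iota_z(F_\ell)}(\xi)=e_{\iota_{y_0}(F_\ell)}(\xi)\le\kappa_0$. Now apply
\eqref{eq:union} to the factors of $Q$.

(b) The group $D_i(H_i)$ commutes with every $Q_\chi$. Indeed, its only non-trivial
first-level states are at $o$ and $y_i$, and the factors of $Q_\chi$ at $y_i$ are
central in the group algebra of $\iota_{y_i}(H_i)$. On the range of $Q_\chi$, the
element $D_i(h)$ acts as $\chi_i(h)\iota_o(D_i(h))$. Using \eqref{eq:abs} with
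$\alpha_\chi(D_i(h))=\chi_i(h)^{-1}$, we obtain
\[
e_{D_i(H_i)}(\psi^+)\le\sum_\chi e_{D_i(H_i)}(Q_\chi\xi)
=e_{D_i(H_i)}(Q\xi)\le e_{D_i(H_i)}(\Pi_i\xi).
\]
As $t_i$ fixes $\xi$, Lemma~\ref{lem:sep} bounds the last expression by
$e_{D_i(H_i)}(\xi)-\frac14\kappa_i$. It remains to use
$\|\psi-\xi\|=\sqrt\epsilon$.

(c) By \eqref{eq:plain},
$e_{H_i'}(\psi^+)\le e_{\iota_{y_i}(H_i')}(\xi)\le\kappa_i$.

(d) Consider the $m$ projections
\[
\Lambda_z=(1-P_{\iota_z(F_j)})\prod_{y\in Y_5\setminus\{z\}}P_{\iota_y(F_j)},
\qquad z\in Y_5 .
\]
They are mutually orthogonal, and their sum is at most $1-P_{F_{j+1}}$. They are
conjugate under $A$, so the norms $\|\Lambda_z\xi\|$ are equal. Since
$F_j\le F_\ell$, inequality \eqref{eq:plain} gives
\[
e_{F_j}(\psi^+)\le\|\Lambda_o\xi\|^2\le m^{-1}e_{F_{j+1}}(\xi)
\le m^{-1}e_{F_{j+1}}(\psi).
\]
The last step uses $A\le F_{j+1}$, which makes $P_A$ commute with $P_{F_{j+1}}$.

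(e) By \eqref{eq:plain} and Lemma~\ref{lem:sep} applied to $E_j$,
\[
e_{F_j}(\psi^+)\le e_{\iota_{y_0}(E_j')}(\xi)\le4e_{D_0(E_j)}(\xi)
\le8\bigl(e_{D_0(E_j)}(\psi)+\epsilon\bigr).\qedhere
\]
\end{proof}

\subsection{Passing to the next scale}

Put $n_\ell=m^{\ell-2}$. Call an admissible vector $\psi$ \emph{$\ell$-good} if
\[
f_1(\psi)+e_A(\psi)\le n_\ell^{-5/4},\qquad f_2(\psi)\le n_\ell^{-1/8}.
\]
Since $36^\ell\le64^\ell=Cn_\ell^{1/8}$, Lemma~\ref{lem:finitary} shows that an
$\ell$-good vector satisfies
\begin{equation}\label{eq:good}
e_{D_0(E_\ell)}(\psi)\le Cn_\ell^{-1/8}.
\end{equation}
The energy of the top generators and the loss of norm will be controlled together,
by means of
\[
\Phi(\psi)=f_3(\psi)+\tfrac14(1-\|\psi\|^2).
\]

\begin{proposition}\label{pr:scale}
There are constants $\ell_0$ and $C_0$ with the following property. If
$\ell\ge\ell_0$ and $\psi$ is $\ell$-good, then there is an $(\ell+1)$-good vector
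$\tilde\psi$ with $\Phi(\tilde\psi)\le\Phi(\psi)+C_0n_\ell^{-1/16}$.
\end{proposition}

\begin{proof}
Write $n=n_\ell$. Apply Lemma~\ref{lem:step} repeatedly with this $\ell$, putting
$\psi_0=\psi$ and $\psi_{k+1}=\psi_k^+$. Let $\epsilon(k)=e_A(\psi_k)$, and let
$\kappa_i(k)$ be the numbers produced in passing from $\psi_k$ to $\psi_{k+1}$.

For non-negative $a,b,c$ one has $\sqrt{(\sqrt a+b)^2+c}\le\sqrt{a+c}+b$. Hence
(b), induction on $k$ and the Cauchy--Schwarz inequality give, for $j\le k$,
\begin{equation}\label{eq:iter}
\Bigl(e_{D_i(H_i)}(\psi_k)+\tfrac14\sum_{p=j}^{k-1}\kappa_i(p)\Bigr)^{1/2}
\le e_{D_i(H_i)}(\psi_j)^{1/2}
+\Bigl((k-j)\sum_{p=j}^{k-1}\epsilon(p)\Bigr)^{1/2}.
\end{equation}

\medskip

We first estimate $\mathcal E=\sum_{k<n}\epsilon(k)$. For $1\le j<\ell$, parts (d)
and (e) and Lemma~\ref{lem:finitary} yield
\[
\epsilon(j)\le m^{1-j}e_{F_j}(\psi_1)\le C36^jn^{-5/4}.
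\]
Also $\epsilon(0)\le n^{-5/4}$, so the first $\ell$ terms of $\mathcal E$ have sum
at most $Cn^{-9/8}$. For the later terms, parts (d) and (c) give
\[
\epsilon(k+\ell)\le m^{1-\ell}e_{F_\ell}(\psi_{k+1})\le\frac{\kappa_0(k)}{mn}.
\]
By \eqref{eq:iter} with $i=0$, and by \eqref{eq:good},
\[
\sum_{k<n}\kappa_0(k)\le Cn^{-1/8}+8n\mathcal E .
\]
Altogether, $\mathcal E\le Cn^{-9/8}+8\mathcal E/m$. Since $m>8$, it follows that
\begin{equation}\label{eq:cost}
n\mathcal E\le Cn^{-1/8},\qquad\sum_{k<n}\kappa_0(k)\le Cn^{-1/8}.
\end{equation}

\medskip

Next we control $\Phi$. Inequality \eqref{eq:iter} with $i=1,2$, together with
\eqref{eq:cost} and $f_2(\psi)\le n^{-1/8}$, gives
\[
\sum_{k<n}\bigl(\kappa_1(k)+\kappa_2(k)\bigr)\le Cn^{-1/8}.
\]
For $i=3,4$, square \eqref{eq:iter} and use that the energy of an admissible vector
with respect to any group is at most $1$. For all $k\le n$ this gives
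\begin{equation}\label{eq:top}
f_3(\psi_k)+\tfrac14\sum_{p<k}\bigl(\kappa_3(p)+\kappa_4(p)\bigr)
\le f_3(\psi)+Cn^{-1/16}.
\end{equation}
Summing (a) over the first $k$ steps and inserting these estimates, we obtain
\begin{equation}\label{eq:Phi}
\Phi(\psi_k)\le\Phi(\psi)+Cn^{-1/16}\qquad(k\le n).
\end{equation}

\medskip

It remains to find an $(\ell+1)$-good vector among the $\psi_k$. By (c),
$f_2(\psi_{k+1})\le\kappa_3(k)+\kappa_4(k)$. So \eqref{eq:top} implies
$\sum_{k=1}^nf_2(\psi_k)\le C$. Put $h=\sqrt n$, which is an integer; for large
$\ell$ we have $n/2+h<n$. The average over $1\le j\le n/2$ of
\[
f_2(\psi_j)+h\sum_{p=j}^{j+h}\epsilon(p)
\]
is at most $\frac2n\bigl(C+h(h+1)\mathcal E\bigr)\le C/n$, by \eqref{eq:cost}. Fix a
$j$ for which this quantity is at most $C/n$.

Apply \eqref{eq:iter} with $i=1,2$, starting from this $j$. We obtain
$f_2(\psi_k)\le C/n$ for $j\le k\le j+h$, and
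\[
\sum_{p=j}^{j+h-1}\bigl(\kappa_1(p)+\kappa_2(p)\bigr)\le C/n .
\]
By (c), $f_1(\psi_{p+1})\le\kappa_1(p)+\kappa_2(p)$. Therefore
\[
\sum_{k=j+1}^{j+h}\bigl(f_1(\psi_k)+\epsilon(k)\bigr)\le C/n ,
\]
and some $k$ in this range satisfies
\[
f_1(\psi_k)+e_A(\psi_k)\le Cn^{-3/2},\qquad f_2(\psi_k)\le Cn^{-1}.
\]
Since $n_{\ell+1}=mn$, the vector $\tilde\psi=\psi_k$ is $(\ell+1)$-good when $\ell$
is large enough. By \eqref{eq:Phi}, it satisfies the required bound on $\Phi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cubic}}

Choose $\ell_1\ge\ell_0$ such that
$C_0\sum_{\ell\ge\ell_1}n_\ell^{-1/16}\le\frac1{16}$. Suppose that $\mathfrak C$ is
amenable. Then there is a finitely supported unit vector
$\psi\in\ell^2(\mathfrak C)$ with
\[
f_1(\psi)+e_A(\psi)\le n_{\ell_1}^{-5/4},\qquad
f_2(\psi)\le n_{\ell_1}^{-1/8},\qquad f_3(\psi)\le\tfrac1{16}.
\]
Take for $\Sigma$ a finite state-closed set containing its support. With $\Omega$ a
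single point, $\psi$ is $\ell_1$-good and $\Phi(\psi)\le\frac1{16}$.

Proposition~\ref{pr:scale} now provides, for every $\ell\ge\ell_1$, an $\ell$-good
vector $\psi^{(\ell)}$ with $\Phi(\psi^{(\ell)})\le\frac18$. In particular,
$\|\psi^{(\ell)}\|^2\ge\frac12$. By \eqref{eq:support} and \eqref{eq:good},
\[
\frac12\Bigl(1-\frac{|\Sigma|}{|E_\ell|}\Bigr)\le
e_{D_0(E_\ell)}(\psi^{(\ell)})\le Cn_\ell^{-1/8}
\]
for all large $\ell$. This is impossible, because $|E_\ell|$ and $n_\ell$ tend to
infinity while $\Sigma$ is fixed. \qed

\begin{rem}
Degree three is used in the last part of the proof of Proposition~\ref{pr:scale},
where we average twice, over $n$ and over $\sqrt n$ levels. With quadratic activity
only one averaging is available. It gives $f_1=O(1/n)$, which is too weak to start
the next descent. This is consistent with the amenability theorem of \cite{AAV2}.
\end{rem}

\appendix
\section{An inequality for diagonal subgroups}

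\begin{lem}\label{lem:angle}
Let $\rho_0,\rho_1,\rho_2$ be pairwise commuting unitary representations of a finite
group $H$ on one Hilbert space. Put
$P_i=|H|^{-1}\sum_{h\in H}\rho_0(h)\rho_i(h)$ for $i=1,2$. If $\zeta$ is orthogonal
to all vectors fixed by both $\rho_1(H')$ and $\rho_2(H')$, then
\[
\|P_1\zeta\|^2+\|P_2\zeta\|^2\le\tfrac32\|\zeta\|^2 .
\]
\end{lem}

\begin{proof}
Decompose the space into irreducible representations
$\mathcal V_0\otimes\mathcal V_1\otimes\mathcal V_2$ of $H^3$. The projections $P_1$
and $P_2$ respect this decomposition. The vector $\zeta$ has no component in a
summand where both $\mathcal V_1$ and $\mathcal V_2$ are one-dimensional. It
therefore suffices to prove $\|P_1+P_2\|\le\frac32$ on each of the other summands.

This is clear if $P_1$ or $P_2$ vanishes there. Otherwise Schur's lemma gives
$\mathcal V_1\cong\mathcal V_2\cong\overline{\mathcal V_0}$, of dimension $r\ge2$. In
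an orthonormal basis $(u_k)$ of $\mathcal V_0$, the ranges of $P_1$ and $P_2$
consist, respectively, of the vectors
\[
r^{-1/2}\sum_ku_k\otimes\bar u_k\otimes x\qquad\text{and}\qquad
r^{-1/2}\sum_ku_k\otimes y\otimes\bar u_k ,
\]
where $x,y\in\overline{\mathcal V_0}$. These vectors have norms $\|x\|$ and $\|y\|$,
and their inner product is $\langle x,y\rangle/r$. Hence $\|P_1P_2\|=1/r$, and
$\|P_1+P_2\|\le1+\|P_1P_2\|\le\frac32$.
\end{proof}

\end{document}
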